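\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Moser growth on compact surfaces]{Schr\"odinger equations with Moser growth on compact surfaces and the large energy case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing equation $i\partial_tu+\Delta u=(e^{4\pi|u|^2}-1)u$ is globally well posed in $H^1$, with no restriction on the energy, on every flat two dimensional torus, on the round sphere and on every Zoll surface. More generally, this holds on any closed surface which admits one scale invariant Strichartz estimate. We also show that the flow is weakly continuous on sets of bounded energy. The proof combines a zero mass inequality between two scales with a Morawetz estimate spread over all scales, and it does not require any decay of the linear flow.
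\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a smooth, closed, connected Riemannian surface. The inequality of Trudinger \cite{T} and Moser \cite{M}, in the form due to Fontana \cite{F}, reads
\begin{equation}\label{TM}
\sup_{\|\nabla u\|_2\le1,\ \int_\Sigma u=0}\ \int_\Sigma e^{\beta u^2}\,dx<\infty\quad\text{if and only if}\quad\beta\le4\pi .
\end{equation}
For this reason the two dimensional counterpart of the defocusing energy critical Schr\"odinger equation is
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\big(e^{4\pi|u|^2}-1\big)u,\qquad u(0)=u_0\in H^1 .
\end{equation}
Its conserved quantities are the mass $\|u\|_2^2$ and the energy
\[
\mathcal H(u)=\|\nabla u\|_2^2+\frac1{4\pi}\int\big(e^{4\pi|u|^2}-1-4\pi|u|^2\big)\,dx .
\]
The sharp exponent in \eqref{TM} singles out the value $\mathcal H=1$. Above it, the nonlinearity can no longer be estimated by means of the Dirichlet norm.

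In the plane, small solutions of \eqref{NLS} were constructed by Nakamura and Ozawa \cite{NO}. Colliander, Ibrahim, Majdoub and Masmoudi \cite{CIMM} proved global well-posedness for $\mathcal H\le1$. They called the range $\mathcal H>1$ \emph{supercritical}, and showed that there the flow is not uniformly continuous on bounded subsets of $H^1$. For scattering below or at the threshold we refer to \cite{IMMN,BIP,Az}. For the wave equation with the same growth, Struwe \cite{St} obtained global smooth solutions at every energy, by an analysis in light cones which has no direct analogue for \eqref{NLS}.

On a compact manifold there is a further difficulty: waves do not escape, and the same energy may focus many times. On surfaces, defocusing polynomial nonlinearities are covered by the work of Bourgain \cite{B93} and of Burq, G\'erard and Tzvetkov \cite{BGT1}. At critical growth, large data results are known in special geometries, for instance for the quintic equation on $\mathbb T^3$ \cite{IP} and on $\mathbb S^3$ \cite{PTW}, where they are deduced from the Euclidean theorem of \cite{CKSTT}. Equation \eqref{NLS} on compact surfaces was recently studied by Longmou-Moffo and Sy \cite{LS}, who approach the supercritical range through invariant measures. To our knowledge, it was not known on any compact surface whether all solutions of \eqref{NLS}, or even all smooth ones, are global.

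The first part of this paper answers this question in the affirmative for tori and spheres. The only information on the geometry that we need is a scale invariant Strichartz estimate: there exist $q\in[2,\infty)$ and $C>0$ such that
\begin{equation}\label{S}
\Big(\int_0^1\big\|e^{(N^{-2}+it)\Delta}\psi\big\|_\infty^q\,dt\Big)^{1/q}\le CN^{1-\frac2q}\|\psi\|_2,\qquad N\ge1,\quad\psi\in L^2(\Sigma).
\end{equation}
For $q=\infty$ this is true on every closed surface, and we ask for one finite exponent, however large.

\begin{thm}\label{main}
Assume that $\Sigma$ satisfies \eqref{S}. Then for every $u_0\in H^1(\Sigma)$ problem \eqref{NLS} has a unique solution $u\in C(\R;H^1(\Sigma))$. Mass and energy are conserved, and for each $T>0$ the map $u_0\mapsto u\in C([-T,T];H^1(\Sigma))$ is Lipschitz in a neighborhood of every point of $H^1(\Sigma)$. If $u_0$ is smooth, then so is $u$.
\end{thm}

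\noindent Recall that a Zoll surface is one whose geodesics are all closed and of the same length. The round sphere is the simplest example.

\begin{thm}\label{examples}
Every flat torus and every Zoll surface satisfies \eqref{S}. Hence \eqref{NLS} is globally well posed on these surfaces for data of arbitrary energy. The same is true on every rectangle, with Dirichlet or Neumann boundary conditions.
\end{thm}

In the second part we consider data which concentrate. Such data, modeled on the Moser functions, are the natural source of instability. However large their energy, they leave no trace in the weak limit.

\begin{thm}\label{weak}
Assume that $\Sigma$ satisfies \eqref{S}. Let $u_{0,\nu}\rightharpoonup u_0$ weakly in $H^1(\Sigma)$, with $\sup_\nu\mathcal H(u_{0,\nu})<\infty$, and let $u_\nu$, $u$ be the corresponding solutions of \eqref{NLS}. Then $u_\nu\to u$ in $C([-T,T];H^s(\Sigma))$ for all $T>0$ and $s<1$.
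\end{thm}

One of our tools comes from the work on subcritical and critical Moser type inequalities by Cassani, Sani and Tarsi \cite{CST}. They show that the subcritical inequalities already contain the critical one, if one keeps track of their constants and offsets the growth of these constants by a dilation. They also obtain such constants from the \emph{zero mass} inequality
\begin{equation}\label{ZM}
u^*(t)-u^*(T)\le\frac{\|\nabla u\|_2}{\sqrt{4\pi}}\sqrt{\log\frac Tt},\qquad0<t\le T,
\end{equation}
for the decreasing rearrangement $u^*$, a version of an inequality of Alvino \cite{Al} in which the reference scale $T$ is free.

We apply a form of \eqref{ZM} to the flow. Truncating the nonlinearity at the height $4\pi|u|^2=\lambda$ gives a subcritical problem, with a constant of order $\lambda e^\lambda$. If $u$ has small amplitude at the scale $2^{-J}$, then by \eqref{ZM} it can become critically large only below the scale $2^{-(1+\sigma)J}$, where $\sigma$ is positive for every finite energy. We prove that the part of the nonlinearity removed by the truncation is then of size $\lambda e^\lambda\,4^{-(1+\sigma)J}$ in $L^1_{t,x}$ (Proposition \ref{gain}). For $\lambda$ a small multiple of $J$, this is too little to affect frequencies up to $2^J$. Arguing backwards from a supposed blow-up time, we conclude that no energy can be lost at infinite frequency.

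The main new tool is a Morawetz estimate in which each scale carries its own weight, built from the solution (Proposition \ref{window}). It descends from the identity of Lin and Strauss \cite{LSt} and from its frequency localized and bilinear interaction versions \cite{CKSTT,PV}. The way in which we feed it into the Strichartz estimate is in the spirit of the long time Strichartz estimates of Dodson \cite{D}.

\section{Solutions of arbitrary energy: proof of Theorem \ref{main}}

Replacing $u$ by $\sqrt{4\pi}\,e^{-it}u$, we write the equation as
\begin{equation}\label{eq}
i\partial_tu+\Delta u=f(u),\qquad f(z):=e^{|z|^2}z .
\end{equation}
A \emph{solution} on an interval $I$ is a function $u\in C(I;H^1)$ which satisfies \eqref{eq} in the sense of distributions. We write $X\lesssim Y$ for $X\le CY$. For the moment, constants depend only on $\Sigma$.

\subsection{The zero mass inequality on a surface}
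Let $d$ be the Riemannian distance. We use the following standard properties of the heat semigroup for $0<s\le1$, see e.g. \cite{LY}. Its kernel is symmetric and positive, has integral one in each variable, and is bounded by $Cs^{-1}e^{-d(x,y)^2/(Cs)}$. Moreover
\begin{equation}\label{heat}
\|e^{s\Delta}\|_{L^p\to L^r}\lesssim s^{\frac1r-\frac1p}\quad(1\le p\le r\le\infty),\qquad\|\nabla e^{s\Delta}\|_{L^2\to L^\infty}\lesssim s^{-1}.
\end{equation}
For integers $j\ge0$ set
\[
Q_j:=e^{4^{-j}\Delta/8},\qquad S_j:=Q_j^8=e^{4^{-j}\Delta},\qquad D_j:=Q_j-Q_j^7,
\]
so that $S_{j+1}-S_j=Q_jD_j$. With a function $z\in H^1$ we associate
\begin{equation}\label{notation}
\begin{gathered}
v_j:=z-S_jz,\qquad\psi_j:=D_jz,\qquad\phi_j:=Q_j\psi_j=v_j-v_{j+1},\\
b_j:=2^j\|v_j\|_2,\qquad e_j:=2^j\|\psi_j\|_2 .
\end{gathered}
\end{equation}
The first inequality in \eqref{zm} below is the form of \eqref{ZM} that we need.

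\begin{lem}
For $z\in H^1$, $j\ge0$ and $0\le k<n$ one has
\begin{gather}
\|\phi_j\|_\infty\lesssim e_j\lesssim b_j,\qquad\|\Delta\psi_j\|_2\lesssim2^jb_j,\qquad\sum_{i\ge0}b_i^2\lesssim\|\nabla z\|_2^2,\label{LP}\\
\sum_{k\le i<n}\|\phi_i\|_\infty\lesssim\sqrt{n-k}\,\|\nabla z\|_2,\qquad\big|\{|v_j|>1\}\big|\lesssim4^{-j}\|\nabla z\|_2^2,\label{zm}\\
\|S_nz\|_\infty\le C_0\sqrt n\,\|z\|_{H^1},\qquad2^n\|\nabla S_nz\|_\infty+\|\Delta S_nz\|_\infty\lesssim4^n\|z\|_{H^1}.\label{zyg}
\end{gather}
Moreover, uniformly for $z$ in a compact subset of $H^1$,
\begin{equation}\label{small}
\|S_nz\|_\infty=o(\sqrt n)\quad\text{as }n\to\infty,
\end{equation}
and on such a set $\int_\Sigma e^{\beta|z|^2}dx$ is bounded for every $\beta>0$.
\end{lem}

\begin{proof}
For $r\ge0$ we have $(1+r)(e^{-r/8}-e^{-7r/8})\lesssim1-e^{-r}$ and $\sum_j4^j(1-e^{-4^{-j}r})^2\lesssim r$. Hence \eqref{LP} follows from the spectral theorem and \eqref{heat}. The inequalities of Cauchy--Schwarz and Chebyshev give \eqref{zm}. The bounds for $S_nz$ and $\nabla S_nz$ follow from $S_nz=S_0z+\sum_{j<n}Q_j\psi_j$, while $\|\Delta S_nz\|_\infty\lesssim2^n\|\Delta Q_n^7z\|_2\lesssim4^n\|\nabla z\|_2$. To get \eqref{small}, cover the compact set by finitely many small balls with smooth centers and use \eqref{zyg}. Finally, by \eqref{small} and \eqref{zm}, for each $\eps>0$ the set $\{|z|>\eps\sqrt n+1\}$ has measure $O(4^{-n})$ as $n\to\infty$. This gives the last assertion.
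\end{proof}

\subsection{The local theory}
The following result holds on every closed surface. Its proof combines a logarithmic inequality of Brezis--Gallou\"et type \cite{BGa} with the splitting of the datum into a smooth part and a small part, as in \cite{IMM}.

\begin{prop}\label{local}
For every $w\in H^1$ there are $T>0$ and a neighborhood of $w$ on which the solution map of \eqref{eq} is defined and Lipschitz, with values in $C([-T,T];H^1)$. Solutions are determined by their value at one time, and they conserve $\|u\|_2$ and $\int_\Sigma(|\nabla u|^2+e^{|u|^2})\,dx$. A solution which is smooth at one time is smooth on its whole interval of definition.
\end{prop}

\begin{proof}
By \cite{BGT1}, $\|e^{it\Delta}z\|_{L^4([-1,1]\times\Sigma)}\lesssim\|z\|_{H^{1/4}}$. Together with the Sobolev embedding, this gives
\begin{equation}\label{BGT}
\|e^{it\Delta}z\|_{L^4([-1,1];C^{1/8})}\lesssim\|z\|_{H^{7/8}} .
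\end{equation}
Define $\rho>0$ by $16C_0^2\rho^2=\frac18\log2$, and choose a smooth $w_1$ with $\|w-w_1\|_{H^1}\le\rho$. If $\|z-w\|_{H^1}\le\rho$, then for every $j\ge1$
\[
\|z\|_\infty\le\|w_1\|_\infty+2C_0\rho\sqrt j+C2^{-j/8}\|z\|_{C^{1/8}} .
\]
Taking the least $j\ge1$ with $2^{j/8}\ge1+\|z\|_{C^{1/8}}$, we find
\begin{equation}\label{log}
e^{2\|z\|_\infty^2}\le C(w)\big(1+\|z\|_{C^{1/8}}\big)\qquad\text{if }\|z-w\|_{H^1}\le\rho .
\end{equation}
We also have
\[
\|f(y)-f(z)\|_{H^1}\lesssim\big(e^{2\|y\|_\infty^2}+e^{2\|z\|_\infty^2}\big)\big(\|y-z\|_{H^1}+\|y-z\|_\infty\|z\|_{H^1}\big).
\]
Let $X=C([-T,T];H^1)\cap L^4([-T,T];C^{1/8})$, with $T\le1$ so small that $\|e^{it\Delta}w-w\|_{H^1}\le\rho/2$ for $|t|\le T$. On the ball $\|u-e^{it\Delta}w\|_X\le\rho/2$, the map $u\mapsto f(u)\in L^1_tH^1$ has size and Lipschitz constant at most $C(w)T^{1/2}$. By \eqref{BGT}, the Duhamel map is a contraction of this ball when $T$ is small and the datum is close to $w$. This proves the first assertion.

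Now let $u$ be any solution on a compact interval. Its range is compact in $H^1$. Thus $f(u)$ is continuous in $L^2$ and bounded in $W^{1,r}$ for every $r<2$, hence bounded in $H^{7/8}$. By \eqref{BGT} and \eqref{log}, the function $e^{2\|u(t)\|_\infty^2}$ is integrable in time. Uniqueness follows from Gronwall's lemma in $L^2$. Also $f(u)\in L^1_tH^1$, which justifies the usual proof of the conservation laws after regularization by $S_j$. Finally, for integers $s\ge2$ the equation is locally solvable in the algebra $H^s$, and $\|f(z)\|_{H^s}\le C_se^{2\|z\|_\infty^2}\|z\|_{H^s}$. Hence $H^s$ regularity persists, again by Gronwall's lemma.
\end{proof}

\subsection{A Morawetz estimate over all scales}
From now on $u$ is a solution on a compact interval $I$, with
\begin{equation}\label{E}
|I|\le1,\qquad\sup_{t\in I}\|u(t)\|_{H^1}\le E,
\end{equation}
and constants depend only on $\Sigma$ and $E$. The symbols in \eqref{notation} refer to $z=u(t)$. For $\lambda\ge1$ we split $f=f_\lambda^\flat+f_\lambda^\sharp$, where
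\[
f_\lambda^\flat(z):=\min\{e^{|z|^2},e^\lambda\}\,z,\qquad f_\lambda^\sharp(z):=\big(e^{|z|^2}-e^\lambda\big)_+\,z,
\]
and we set
\[
\Lambda_\lambda:=(1+2\lambda)e^\lambda,\qquad h_\lambda(t):=\|f_\lambda^\sharp(u(t))\|_1 .
\]
Note that $h_\lambda$ is nonincreasing in $\lambda$. The map $f_\lambda^\flat$ has Lipschitz constant $\Lambda_\lambda$, so $\|f_\lambda^\flat(u)\|_{H^1}\lesssim\Lambda_\lambda$. By \eqref{LP} and \eqref{heat},
\begin{equation}\label{force}
\|D_jf(u)\|_2+\|(1-S_j)f_\lambda^\flat(u)\|_2+\|S_jf_\lambda^\sharp(u)\|_2\lesssim2^j\big(4^{-j}\Lambda_\lambda+h_\lambda\big).
\end{equation}
The next estimate does not use \eqref{S}.

\begin{prop}\label{window}
There is $n_0$ with the following property. Let $n\ge n_0$ and $|I|\le4^{-n}$, and suppose that $\|S_nu(t_0)\|_\infty\le\sqrt n/8$ for some $t_0\in I$. Then
\begin{equation}\label{windowineq}
\int_Ih_n(t)\,dt\lesssim\frac{4^{-n}}n .
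\end{equation}
\end{prop}

\begin{proof}
We take $\lambda=n$ and omit this subscript. Set
\[
g:=\big(e^{|u|^2}-e^n\big)_+,\qquad G(t):=\int_\Sigma g|u|^2\,dx,\qquad\Phi(s):=\int_0^s(e^r-e^n)_+\,dr .
\]
Then $f^\sharp(u)=gu$, $h\le G/\sqrt n$ and $\Phi(|u|^2)\le g$. Since $z\mapsto\Phi(|z|^2)$ is convex, Jensen's inequality gives
\begin{equation}\label{jensen}
\int_\Sigma\Phi(|S_ju|^2)\,dx\le\int_\Sigma\Phi(|u|^2)\,dx\le h .
\end{equation}
By \eqref{LP} there is $C_1\ge1$ such that $\sum_{j:\,e_j>\delta}\|\phi_j\|_\infty\le C_1/\delta$ for all $\delta>0$. We fix
\[
\delta:=\frac{8C_1}{\sqrt n},\qquad\theta_j(t):=\frac1{1+e_j(t)^2/\delta^2},\qquad J:=n+\lceil\log_4n\rceil .
\]

\medskip
\noindent\emph{Step 1: the weights.} Fix $j\ge J$ and write $N=2^j$. Let $2r_0$ be less than the injectivity radius, and so small that $d=d(x,y)$ satisfies $\nabla_x^2d\ge0$ and $\Delta_xd\ge1/(2d)$ for $0<d\le2r_0$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,r_0]$ and to $0$ on $[2r_0,\infty)$. Consider the vector field in $x$
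\[
Z(x,y):=\chi(d)\,\omega(d)\,\nabla_xd,\qquad\omega(d):=\frac d{\sqrt{1+N^2d^2}} .
\]
As $d^2$ is smooth on the support of $\chi$, so is $Z$, and $|\nabla_x^kZ|\lesssim N^{k-1}$ for $k=0,1,2$. We have $\nabla_xZ=(\chi\omega)'\,\nabla_xd\otimes\nabla_xd+\chi\omega\,\nabla_x^2d$, with $\omega'\ge0$ and $0\le\omega\le1/N$. Therefore
\[
\nabla_xZ\ge-\frac{C_2}N,\qquad\dv_xZ+\frac{C_2}N\ge\frac1{2\sqrt{1+N^2d^2}},
\]
the first inequality being one of quadratic forms. Define
\[
\mu:=\theta_jN^2|\psi_j|^2,\qquad M:=\int_\Sigma\mu\,dy=\theta_je_j^2,\qquad W(t,x):=\int_\Sigma Z(x,y)\mu(t,y)\,dy .
\]
Since $\theta_je_j\le\min\{\delta,e_j\}$, we have $M\lesssim\min\{\delta b_j,b_j^2\}$. Also
\begin{equation}\label{W}
\|\nabla^kW\|_\infty\lesssim MN^{k-1}\quad(k=0,1,2),\qquad\nabla W\ge-C_2M/N .
\end{equation}
The inequality $|\phi_j|^2\le Q_j(|\psi_j|^2)$ and the Gaussian bound for the kernel of $Q_j$ show that
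\begin{equation}\label{P}
\theta_j|\phi_j|^2\lesssim P\lesssim M,\qquad\text{where }P:=\dv W+C_2M/N .
\end{equation}
Differentiating $\mu$ and using $\theta_je_j^2\le\delta^2$, we get $\|\partial_t\mu\|_1\le4\theta_je_jN\|\partial_t\psi_j\|_2$. As $\partial_t\psi_j=i\Delta\psi_j-iD_jf(u)$, it follows from \eqref{LP} and \eqref{force} that
\begin{equation}\label{Wt}
\|\partial_tW\|_\infty\lesssim N\theta_je_j\big(b_j+N^{-2}\Lambda+h\big)\lesssim Nb_j\big(\delta+N^{-2}\Lambda+h\big).
\end{equation}

\medskip
\noindent\emph{Step 2: one scale.} The function $v=v_j$ solves $i\partial_tv+\Delta v=F$, where $F=(1-S_j)f(u)$. It satisfies $\|v\|_2=b_j/N$ and $\|\nabla v\|_2\le E$. Let
\[
\mathcal V_j(t):=\int_\Sigma W\cdot\im(\bar v\nabla v)\,dx,\qquad\text{so that }|\mathcal V_j|\lesssim4^{-j}.
\]
The operator $2W\cdot\nabla+\dv W$ is skew-symmetric. Using this and integrating by parts, we find
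\begin{equation}\label{virial}
\begin{split}
\mathcal V_j'={}&\int_\Sigma\partial_tW\cdot\im(\bar v\nabla v)\,dx+\int_\Sigma\nabla\dv W\cdot\re(\bar v\nabla v)\,dx\\
&+2\re\int_\Sigma\nabla W(\nabla\bar v,\nabla v)\,dx+\mathcal T(F),
\end{split}
\end{equation}
where
\[
\mathcal T(F):=\re\int_\Sigma\bar F\,\big(2W\cdot\nabla v+v\dv W\big)\,dx .
\]
To justify \eqref{virial}, one applies it to $S_kv$ and $S_kF$, integrates in time and lets $k\to\infty$. This is allowed because $v\in C(I;H^1)$ and $F\in C(I;L^2)$.

By \eqref{Wt} and \eqref{W}, the first two terms of \eqref{virial} are $O\big(b_j^2(\delta+N^{-2}\Lambda+h)\big)$. The third is at least $-CM/N\ge-C\delta b_j^2$. Since $|\mathcal T(F_1)|\lesssim MN^{-1}\|F_1\|_2$ for all $F_1\in L^2$, estimate \eqref{force} gives
\[
\mathcal T(F)=\mathcal T(gu)+O\big(b_j^2(N^{-2}\Lambda+h)\big).
\]
From $2\re(g\bar u\nabla u)=\nabla\big(\Phi(|u|^2)\big)$ we obtain
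\begin{align*}
\mathcal T(gu)={}&-\int_\Sigma\Phi(|u|^2)\dv W\,dx-2\re\int_\Sigma g\bar u\,W\cdot\nabla S_ju\,dx\\
&-\frac{C_2M}N\int_\Sigma g\re(\bar uv)\,dx+\int_\Sigma Pg\re(\bar uv)\,dx .
\end{align*}
By \eqref{jensen}, \eqref{W} and \eqref{zyg}, the first two terms are $O(Mh)$ and the third is $O(MG/N+Mh)$. In the last one we use the convexity of $\Phi$:
\[
2g\re(\bar uv)=g|v|^2+\Phi'(|u|^2)\big(|u|^2-|S_ju|^2\big)\ge g|v|^2-\Phi(|S_ju|^2).
\]
In view of \eqref{P} and \eqref{jensen}, we arrive at
\begin{equation}\label{onescale}
\mathcal V_j'\ge c\int_\Sigma g\,\theta_j|\phi_j|^2|v_j|^2\,dx-Cb_j^2\big(\delta+4^{-j}\Lambda+h+2^{-j}G\big).
\end{equation}

\medskip
\noindent\emph{Step 3: the sum over the scales.} Let $I'\subset I$ be the largest interval containing $t_0$ on which $\|S_nu\|_\infty\le\sqrt n/6$. If $n_0$ is large, then $\|S_Ju\|_\infty\le\sqrt n/4$ on $I'$, by \eqref{zm}. We claim that on $I'$
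\begin{equation}\label{coercive}
G\le2^{10}\int_\Sigma g\sum_{j\ge J}\theta_j|\phi_j|^2|v_j|^2\,dx+C4^{-J}.
\end{equation}
Consider a point at which $r:=|u|>\sqrt n$, and let $\ell=\lceil r^2\rceil$. By \eqref{zm}, the points at which $|v_{J+\ell}|>1$ contribute at most $C\sum_\ell\ell e^\ell4^{-J-\ell}\lesssim4^{-J}$ to $G$. At any other point we have $|v_J|\ge3r/4$, and there is a first index $k\in(J,J+\ell]$ with $|v_k|\le r/2$. Thus
\[
\sum_{J\le j<k}|\phi_j|\ge\frac r4,\qquad|v_j|>\frac r2\quad\text{for }J\le j<k .
\]
The indices with $e_j>\delta$ contribute at most $\sqrt n/8\le r/8$ to this sum. For the remaining ones $\theta_j\ge1/2$, and by Cauchy--Schwarz the sum of $|\phi_j|^2$ over them is at least $r^2/(64\ell)\ge2^{-7}$. Hence $\sum_{j\ge J}\theta_j|\phi_j|^2|v_j|^2\ge2^{-10}r^2$, which proves \eqref{coercive}.

Now integrate \eqref{onescale} over $I'$ and sum over $j\ge J$. Since $\sum_jb_j^2\lesssim1$, we get
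\[
\int_{I'}G\,dt\lesssim4^{-J}+4^{-n}\big(n^{-1/2}+4^{-n}\Lambda\big)+n^{-1/2}\int_{I'}G\,dt .
\]
The integral of $G$ is finite, so the last term can be absorbed when $n_0$ is large. As $4^{-J}\le4^{-n}/n$ and $\Lambda\lesssim3^n$, we obtain $\int_{I'}G\,dt\lesssim4^{-n}n^{-1/2}$. This gives \eqref{windowineq} with $I'$ in place of $I$.

Finally, by the equation, \eqref{zyg} and \eqref{heat},
\[
\int_{I'}\|\partial_tS_nu\|_\infty\,dt\lesssim\int_{I'}\big(4^n+\sqrt n\,\Lambda+4^nh\big)\,dt\lesssim1 .
\]
Therefore $\|S_nu\|_\infty\le\sqrt n/8+C<\sqrt n/6$ on $I'$, and $I'=I$ by continuity.
\end{proof}

\subsection{From short to long time intervals}
From here on we assume \eqref{S}. It allows us to count the times at which a given frequency focuses.

\begin{lem}\label{count}
Let $\lambda\ge1$ and set $\Gamma_j:=4^{-j}\Lambda_\lambda+\int_Ih_\lambda\,dt$. For $0<a\le b$, the set
\[
X:=\{t\in I:\ \|\phi_j(t)\|_\infty\ge a,\ e_j(t)\le b\}
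\]
can be covered by at most $C(b/a)^{q+1}(1+4^j\Gamma_j/a)$ intervals of length $4^{-j}$. Moreover, for $0<a\le1$ and $n\ge1$,
\begin{gather}
\big|\{t\in I:\ \|\phi_j(t)\|_\infty\ge a\}\big|\lesssim a^{-q-2}\,\Gamma_j,\label{time}\\
\big|\{(t,x)\in I\times\Sigma:\ |v_n(t,x)|>2\}\big|\lesssim n^{q+3}4^{-n}\,\Gamma_n .\label{spacetime}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{force}, $\int_I2^j\|D_jf(u)\|_2\,dt\lesssim4^j\Gamma_j$. Given a small constant $c>0$, we can thus divide $I$ into at most $C(1+4^j\Gamma_j/a)$ closed intervals, on each of which this integral is at most $ca$. Let $I_1$ be one of them which meets $X$, let $t_1=\min(X\cap I_1)$, and put
\[
y(s):=\|Q_je^{is\Delta}\psi_j(t_1)\|_\infty .
\]
If $c$ is small, Duhamel's formula and \eqref{heat} give $y(t-t_1)\ge a/2$ for all $t\in X\cap I_1$. Since $\|\psi_j(t_1)\|_2\le2^{-j}b$, we have $\int_0^1y^q\,ds\lesssim4^{-j}b^q$ by \eqref{S}, and $y$ has Lipschitz constant at most $C4^jb$. So each point of $[0,1]$ with $y\ge a/2$ lies in a subinterval of length comparable to $4^{-j}a/b$ on which $y\ge a/4$. It follows that a $4^{-j}$-separated subset of $X\cap I_1$ has at most $C(b/a)^{q+1}$ elements. This proves the first assertion.

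Since $e_j\lesssim1$ and $4^j\Gamma_j\ge1$, a constant value of $b$ gives \eqref{time}. If $|v_n(t,x)|>2$, then either $|v_{2n}(t,x)|>1$, or $\|\phi_j(t)\|_\infty\ge1/n$ for some $j\in[n,2n)$. By \eqref{zm}, the first case occurs on a set of measure $O(4^{-2n})$. By \eqref{time}, the second occurs on a set of times of measure $O(n^{q+3}\Gamma_n)$, and at each time $\{|v_n|>2\}$ has area $O(4^{-n})$. This proves \eqref{spacetime}.
\end{proof}

The count in Lemma \ref{count} involves the unknown quantity $\int_Ih_\lambda\,dt$. Proposition \ref{window} bounds this quantity in terms of the count, with a small factor. Together they give the estimate announced in the Introduction.

\begin{prop}\label{gain}
There are $\sigma\in(0,1/5]$ and $J_0$, depending only on $\Sigma$ and $E$, with the following property. If $J\ge J_0$, $16\le\lambda\le J/64$ and $\|S_Ju(t)\|_\infty\le\sqrt\lambda/2$ for all $t\in I$, then
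\[
\int_Ih_\lambda\,dt\lesssim\Lambda_\lambda\,4^{-(1+\sigma)J}.
\]
\end{prop}

\begin{proof}
Let $m:=\int_Ih_\lambda\,dt$, which is finite, so that $\Gamma_j=4^{-j}\Lambda_\lambda+m$. For $t\in I$, let $n(t)\le\infty$ be the first integer $n\ge J$ with $\|S_nu(t)\|_\infty>\sqrt n/8$. Since $\|S_Ju\|_\infty\le\sqrt J/16$, we have $n(t)>J$. Then $m\le m_1+m_2$, where $m_1$ and $m_2$ are the integrals of $|f(u)|$ over $\{\lambda<|u|^2\le n(t)\}$ and $\{|u|^2>n(t)\}$ respectively.

If $\lambda<|u|^2\le J+1$, then $|v_J|>2$. If $n<|u|^2\le n+1$ with $J<n<n(t)$, then $|v_n|>2$. Hence, by \eqref{spacetime},
\begin{equation}\label{m1}
m_1\lesssim\sum_{n\ge J}\sqrt n\,e^n\,n^{q+3}4^{-n}\Gamma_n\lesssim(3/4)^J\,\Gamma_J\le4^{-J/5}\big(4^{-J}\Lambda_\lambda+m\big).
\end{equation}

To estimate $m_2$, let $A\ge1$ be a large constant and let $X_j$ be the set of $t\in I$ such that
\[
\|S_ju(t)\|_\infty\le\frac{\sqrt j}8,\qquad\|\phi_j(t)\|_\infty\ge\frac1{128\sqrt j},\qquad e_j(t)\le\frac A{\sqrt j}.
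\]
By Lemma \ref{count}, $X_j$ is covered by $O(\sqrt j\,4^j\Gamma_j)$ closed subintervals of $I$ of length at most $4^{-j}$, and we may assume that each of them meets $X_j$. Proposition \ref{window} applies to each, so
\begin{equation}\label{Xj}
\int_{X_j}h_j\,dt\lesssim j^{-1/2}\,\Gamma_j,\qquad j\ge n_0 .
\end{equation}

Now fix $t$ with $n=n(t)<\infty$. Then $\sum_{J\le j<n}\|\phi_j\|_\infty\ge\sqrt n/16$. We discard three groups of indices from this sum.
\begin{itemize}
\item[i)] Those with $j<(1+\sigma)J$ contribute at most $C\sqrt{\sigma J+1}$, by \eqref{zm}.
\item[ii)] Those with $e_j>A/\sqrt j$ contribute at most $CA^{-1}\sqrt n\sum_je_j^2$, by \eqref{LP}.
\item[iii)] Those with $\|\phi_j\|_\infty<1/(128\sqrt j)$ contribute at most $\sqrt n/64$.
\end{itemize}
We fix $\sigma$ small and $A$ large, and take $J_0$ large, so that the first two contributions are also at most $\sqrt n/64$. Each remaining index satisfies $t\in X_j$ and $\|\phi_j\|_\infty\le CA\sqrt n/j$. Therefore
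\[
\sum_{(1+\sigma)J\le j<n(t)}\frac1j\,\mathbf 1_{X_j}(t)\ge c>0 .
\]
On the other hand, $|f(u)|\le2|f_j^\sharp(u)|$ wherever $|u|^2>n(t)$, for every $j<n(t)$. Using \eqref{Xj}, we obtain
\[
m_2\lesssim\sum_{j\ge(1+\sigma)J}\frac1j\int_{X_j}h_j\,dt\lesssim\sum_{j\ge(1+\sigma)J}j^{-3/2}\,\Gamma_j\lesssim4^{-(1+\sigma)J}\Lambda_\lambda+J^{-1/2}m .
\]
We add this to \eqref{m1}. For $J_0$ large, the terms containing $m$ are absorbed.
\end{proof}

\subsection{No energy is lost at infinite frequency}
Set
\[
\eta:=\sigma/100,\qquad\lambda_j:=4\eta j .
\]
Then $\lambda_j\le j/64$ and $\Lambda_{\lambda_j}\lesssim e^{5\eta j}\le2^{\sigma j}$. Fix an integer $k_0\ge J_0$ with $\lambda_{k_0}\ge16$. For $j\ge k_0$, Proposition \ref{gain} shows that
\begin{equation}\label{gain2}
\sup_{t\in I}\|S_ju(t)\|_\infty\le\sqrt{\eta j}\qquad\Longrightarrow\qquad\int_Ih_{\lambda_j}\,dt\lesssim4^{-j}2^{-\sigma j}.
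\end{equation}
The point of the next two statements is that they are uniform in $K$.

\begin{lem}\label{duhamel}
Let $k_0\le k\le K$, and suppose that $\|S_ju(t)\|_\infty\le\sqrt{\eta j}$ for all $t\in I$ and $k\le j\le K$. Then
\[
\int_I\|S_{K+1}f(u)\|_{H^1}\,dt\le C_3\big(e^k|I|+2^{-\sigma k}\big).
\]
\end{lem}

\begin{proof}
Let $U:=S_{2K}u$, and write
\[
f(u)=f_{\lambda_K}^\sharp(u)+\big(f_{\lambda_K}^\flat(u)-f_{\lambda_K}^\flat(U)\big)+f_{\lambda_K}^\flat(U).
\]
The operator $S_{K+1}$ maps $L^1$, $L^2$ and $H^1$ into $H^1$, with norms $O(4^K)$, $O(2^K)$ and $1$. By \eqref{gain2}, the first term contributes $O(2^{-\sigma K})$. Since $\|u-U\|_2\lesssim4^{-K}$, the second contributes $O(2^{(\sigma-1)K})$. For the third we have
\[
\|f_{\lambda_K}^\flat(U)\|_{H^1}\lesssim e^{2Y},\qquad Y(t):=\min\{\|U(t)\|_\infty^2,\lambda_K\}.
\]
Let $k\le n<2K$. We apply \eqref{time} with $\lambda=\lambda_{\min\{n,K\}}$. By \eqref{gain2}, in this case $\Gamma_n\lesssim2^{-(2-\sigma)\min\{n,K\}}\le2^{-9n/10}$, and so
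\[
\big|\{t\in I:\ \|\phi_n(t)\|_\infty\ge n^{-2}\}\big|\lesssim2^{-n/2}.
\]
For $k\le j\le K$ we have $U=S_ju+\sum_{j\le n<2K}\phi_n$ and $\sqrt{\eta j}+1\le\sqrt{\lambda_j}$. Hence $|\{Y>\lambda_j\}|\lesssim2^{-j/2}$, and
\[
\int_Ie^{2Y}\,dt\lesssim e^{8\eta k}|I|+\sum_{j\ge k}e^{8\eta(j+1)}2^{-j/2}\lesssim e^k|I|+2^{-k/4}.\qedhere
\]
\end{proof}

\begin{prop}\label{stable}
Let $E>0$ and $w\in H^1$. For every sufficiently small $\eps>0$ there are $\tau\in(0,1]$ and $k$ with the following property. Let $u$ be a solution satisfying \eqref{E} with $|I|\le\tau$, and let $K\ge k$. If $\|S_{K+1}(u(t_0)-w)\|_{H^1}\le\eps/8$ for some $t_0\in I$, then
\begin{equation}\label{close}
\|S_{K+1}(u(t)-w)\|_{H^1}\le\eps\qquad\text{for all }t\in I .
\end{equation}
\end{prop}

\begin{proof}
Since $S_j=S_{j+1}^4$, it follows from \eqref{zyg} that for $1\le j\le K$
\begin{equation}\label{compare}
\|S_jz\|_\infty\le C_0\sqrt{j+1}\,\|S_{j+1}z\|_{H^1}\le2C_0\sqrt j\,\|S_{K+1}z\|_{H^1}.
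\end{equation}
Let $4C_0\eps\le\sqrt\eta$. By \eqref{small} we can choose $k\ge k_0$ so that $\|S_jw\|_\infty\le\frac12\sqrt{\eta j}$ for all $j\ge k$, and $C_32^{-\sigma k}\le\eps/8$. Then we choose $\tau$ so that $C_3e^k\tau\le\eps/8$, and $\|e^{is\Delta}w-w\|_{H^1}\le\eps/8$ for $|s|\le\tau$.

Let $I'\subset I$ be the largest interval containing $t_0$ on which the inequality in \eqref{close} holds. By \eqref{compare}, the hypothesis of Lemma \ref{duhamel} is satisfied on $I'$. Duhamel's formula reads
\begin{align*}
u(t)-w={}&e^{i(t-t_0)\Delta}(u(t_0)-w)+\big(e^{i(t-t_0)\Delta}w-w\big)\\
&-i\int_{t_0}^te^{i(t-s)\Delta}f(u(s))\,ds .
\end{align*}
Applying $S_{K+1}$, we get $\|S_{K+1}(u(t)-w)\|_{H^1}\le\eps/2$ on $I'$. By continuity, $I'=I$.
\end{proof}

We can now complete the proof of Theorem \ref{main}. Let $u$ be the maximal solution given by Proposition \ref{local}, and suppose that its forward time of existence $T^*$ is finite. By the conservation laws, $\|u(t)\|_{H^1}\le E$ for some $E$. Choose $t_\nu\uparrow T^*$ such that $u(t_\nu)\rightharpoonup w$ weakly in $H^1$. Given a small $\eps>0$, let $\tau$ and $k$ be as in Proposition \ref{stable}, and fix $t\in[0,T^*)$ with $T^*-t\le\tau$.

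For each $K\ge k$ the operator $S_{K+1}$ is compact on $H^1$, so $\|S_{K+1}(u(t_\nu)-w)\|_{H^1}\le\eps/8$ for large $\nu$. Proposition \ref{stable}, applied on $[t,t_\nu]$ with $t_0=t_\nu$, gives $\|S_{K+1}(u(t)-w)\|_{H^1}\le\eps$. Letting $K\to\infty$, we find $\|u(t)-w\|_{H^1}\le\eps$.

Thus $u(t)\to w$ strongly in $H^1$ as $t\uparrow T^*$, and Proposition \ref{local} extends $u$ beyond $T^*$. This is a contradiction. Negative times are treated by considering $\bar u(-t)$. The other assertions of the theorem follow from Proposition \ref{local}, since the compact set $u([-T,T])$ is covered by finitely many of the neighborhoods given there. \qed

\section{Flat tori and Zoll surfaces: proof of Theorem \ref{examples}}

The linear estimates of this section are essentially known, see \cite{B93} for the square torus and \cite{BGT2,H} for Zoll manifolds. Since any finite $q$ suffices, they have short proofs, which we include.

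\subsection{Flat tori}
Let $\xi_1,\xi_2$ be a basis of the lattice of frequencies. Up to a constant factor, $e^{(2N^{-2}+it)\Delta}$ is the convolution with
\[
\mathcal K_t(x)=\sum_{k_1,k_2\in\mathbb Z}e^{-2|\xi|^2/N^2}e^{i(x\cdot\xi-t|\xi|^2)},\qquad\xi=k_1\xi_1+k_2\xi_2 .
\]
Let $0<|t|\le1$ and fix $k_2$. As a function of $k_1$, the phase has the constant second derivative $-2t|\xi_1|^2$. By van der Corput's test \cite[Theorem 2.2]{GK}, the sum of $e^{i(x\cdot\xi-t|\xi|^2)}$ over $\ell$ consecutive values of $k_1$ is $O(\ell|t|^{1/2}+|t|^{-1/2})$. The weight $e^{-2|\xi|^2/N^2}$ equals $e^{-ck_2^2/N^2}$ times a Gaussian in $k_1$, of height one and width comparable to $N$. We write this Gaussian as the integral of the indicator functions of its superlevel sets, which are intervals. Summing over $k_2$, we obtain
\begin{equation}\label{weyl}
N^{-2}\|\mathcal K_t\|_\infty\lesssim|t|^{1/2}+(N^2|t|)^{-1/2}.
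\end{equation}

Let $\|\psi\|_2=1$ and $Y_\alpha:=\{t\in[0,1]:\|e^{(N^{-2}+it)\Delta}\psi\|_\infty\ge\alpha N\}$. By \eqref{heat}, this set is empty unless $\alpha\lesssim1$. Let $L\ge1$ be an integer. Suppose that $t_1,\dots,t_R\in Y_\alpha$ lie in an interval of length $1/L$ and are $LN^{-2}$-separated. There are points $x_r$ such that the functions $\zeta_r:=N^{-1}e^{(N^{-2}-it_r)\Delta}\delta_{x_r}$ satisfy $|\langle\psi,\zeta_r\rangle|\ge\alpha$. By Cauchy--Schwarz, \eqref{heat} and \eqref{weyl},
\[
\alpha^2R^2\le\sum_{r,s}|\langle\zeta_r,\zeta_s\rangle|\le CR+CR^2L^{-1/2}.
\]
Taking $L$ equal to a large multiple of $\alpha^{-4}$, we get $R\lesssim\alpha^{-2}$. We divide $[0,1]$ into $L$ equal intervals and choose a maximal separated subset of $Y_\alpha$ in each. This gives
\[
|Y_\alpha|\lesssim L\cdot\alpha^{-2}\cdot LN^{-2}\lesssim\alpha^{-10}N^{-2}.
\]
Integration in $\alpha$ yields \eqref{S} with $q=11$.

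\subsection{Zoll surfaces}
Property \eqref{S} is unchanged when the metric is multiplied by a constant, so we may assume that the geodesics have length $2\pi$. We use three classical results.
\begin{itemize}
\item[i)] There are an integer $\gamma\ge0$ and a constant $C$ such that each eigenvalue of $-\Delta$ lies within distance $C$ of $(k+\gamma/4)^2$ for some integer $k\ge0$; see \cite{We,CdV}. We assign to each eigenvalue one such $k$, and we denote by $\Pi_k$ the corresponding spectral projections.
\item[ii)] Sogge's estimate for spectral clusters \cite{So} gives $\|\Pi_k\psi\|_8\lesssim(1+k)^{1/4}\|\Pi_k\psi\|_2$.
\item[iii)] Bourgain's estimate for the squares \cite{B89} gives, for $R\ge1$,
\[
\Big\|\sum_{0\le\ell\le R}a_\ell e^{it\ell^2}\Big\|_{L^8(0,2\pi)}\lesssim R^{1/4}\Big(\sum_\ell|a_\ell|^2\Big)^{1/2}.
\]
\end{itemize}
Let $\mathcal A:=\sum_k\frac1{16}(4k+\gamma)^2\Pi_k$, and suppose that $\Pi_k\psi=0$ for $k>R$. We apply iii) at each point of $\Sigma$, and then Minkowski's inequality and ii). The result is
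\[
\|e^{-it\mathcal A}\psi\|_{L^8([0,1]\times\Sigma)}\lesssim R^{1/4}\Big(\sum_k\|\Pi_k\psi\|_8^2\Big)^{1/2}\lesssim R^{1/2}\|\psi\|_2 .
\]
The operator $\Delta+\mathcal A$ is bounded on $L^2$ and commutes with each $\Pi_k$. Hence the same estimate holds for
\[
e^{it\Delta}\psi=\sum_{p\ge0}\frac{(it)^p}{p!}\,e^{-it\mathcal A}(\Delta+\mathcal A)^p\psi .
\]
For general $\psi\in L^2$, a dyadic decomposition in $k$ now gives
\[
\big\|e^{(\frac12N^{-2}+it)\Delta}\psi\big\|_{L^8([0,1]\times\Sigma)}\lesssim\sum_{j\ge0}2^{j/2}e^{-c4^j/N^2}\|\psi\|_2\lesssim N^{1/2}\|\psi\|_2 .
\]
By \eqref{heat}, $e^{\frac12N^{-2}\Delta}$ maps $L^8$ into $L^\infty$ with norm $O(N^{1/4})$. This proves \eqref{S} with $q=8$.

\subsection{Rectangles}
Let $\Omega$ be a rectangle. Odd reflection across its sides identifies $H_0^1(\Omega)$ with the space of functions in $H^1$ of a flat torus which are odd in each variable. Even reflection does the same for $H^1(\Omega)$ and even functions. These identifications intertwine the linear flows, and they commute with the nonlinearity because it is odd. By uniqueness, the flow on the torus preserves both symmetry classes. Thus Theorem \ref{main} carries over to $\Omega$, and Theorem \ref{examples} is proved. \qed

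\section{Weak continuity of the flow: proof of Theorem \ref{weak}}

We keep the normalization \eqref{eq}. By the conservation laws, $\|u_\nu(t)\|_{H^1}\le E$ for all $\nu$ and $t$, with some $E$.

We first show that the $u_\nu$ are equicontinuous on $[-T,T]$ with values in $L^2$. Otherwise, along a subsequence, there are times with $t_\nu-s_\nu\to0$ and $\|u_\nu(t_\nu)-u_\nu(s_\nu)\|_2\ge c>0$. We may assume that $u_\nu(t_\nu)\to w$ weakly in $H^1$ and strongly in $L^2$. For small $\eps$ and large $K$, Proposition \ref{stable} and \eqref{LP} give
\[
\limsup_{\nu\to\infty}\|u_\nu(s_\nu)-w\|_2\le\eps+C2^{-K},
\]
which is a contradiction.

By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence which converges in $C([-T,T];L^2)$ to some $U$. Along it, $u_\nu(t)\rightharpoonup U(t)$ in $H^1$ for each $t$. Fix $t_0$ and apply Proposition \ref{stable} with $w=U(t_0)$. Letting $\nu\to\infty$ and then $K\to\infty$, we obtain $\|U(t)-U(t_0)\|_{H^1}\le\eps$ for $|t-t_0|\le\tau$. Hence $U\in C([-T,T];H^1)$.

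It remains to pass to the limit in the nonlinearity. Let $I\subset[-T,T]$ be a compact interval with $|I|\le1$. By \eqref{small}, $\|S_jU\|_\infty\le\frac12\sqrt{\eta j}$ on $I$ for all large $j$. For fixed $j$ we have $S_ju_\nu\to S_jU$ uniformly, so \eqref{gain2} applies to $u_\nu$ when $\nu$ is large. Since $f_{\lambda_j}^\flat$ is Lipschitz,
\[
\limsup_{\nu\to\infty}\|f(u_\nu)-f(U)\|_{L^1(I\times\Sigma)}\le C4^{-j}+\|f_{\lambda_j}^\sharp(U)\|_{L^1(I\times\Sigma)} .
\]
The right hand side tends to zero as $j\to\infty$, by dominated convergence. Thus $U$ is a solution with $U(0)=u(0)$, and $U=u$ by uniqueness. Therefore the whole sequence converges in $C([-T,T];L^2)$, and by interpolation in $C([-T,T];H^s)$ for every $s<1$. \qed

\section{Final remarks}

\begin{rem}
The value $\mathcal H=1$ plays no role in the proofs. The size of the energy affects only the constants, in particular the exponent $\sigma$ of Proposition \ref{gain}. This is compatible with instabilities of the kind found in \cite{CIMM}, because the Lipschitz bounds of Theorem \ref{main} are local, and we do not claim that they are uniform on bounded sets.
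\end{rem}

\begin{rem}
The defocusing sign is used in two places. It provides the bound \eqref{E}, and it makes the main term in \eqref{onescale} positive. In particular, Propositions \ref{window}, \ref{gain} and \ref{stable} require no bound on the potential energy.
\end{rem}

\begin{rem}
Estimate \eqref{S} is used only in the proof of Lemma \ref{count}. It passes to quotients by finite groups of isometries acting freely, so our results also cover flat Klein bottles and the round projective plane. On a general closed surface, the method of \cite{BGT1} gives scale invariant estimates only on time intervals of length about $1/N$, which is not enough for Proposition \ref{gain}. We know of no closed surface on which \eqref{S} fails for every finite $q$, and we do not know whether Theorem \ref{main} holds without this assumption.
\end{rem}

\end{document}
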